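\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\s}{\mathfrak s}
\newcommand{\lsl}{\mathfrak{sl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{N}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
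\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Oda's factorization and the Mumford--Tate conjecture]{Hilbert modular varieties, Oda's factorization, and the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A modular elliptic curve $E$ over a totally real field of degree $d$ determines a piece $M$ of rank $2^d$ in the cohomology of a Hilbert modular variety. The Oda--Hamahata conjecture predicts that $M$ is the tensor product of the first cohomology groups of the conjugates of $E$. Factorizations of this kind have been obtained separately for the Hodge structure and for the Galois representation, but for $d\ge3$ they were not known to be related. We prove that the Galois action preserves the Hodge-theoretic factorization, for every $d$, every $E$ with nonintegral $j$-invariant, and a set of primes $\ell$ containing all totally split primes of good reduction. We deduce the Mumford--Tate conjecture for $M$ at these primes when the field is Galois over $\Q$ or no two conjugates of $E$ are isogenous.
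\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve over $\Q$ is a quotient of a modular curve, so one map identifies both its periods and its Tate modules with those of a modular form. Over a totally real field $K$ of degree $d>1$ there is no such map from the Hilbert modular variety. In its place Hamahata \cite{hamahata}, following Oda \cite{oda}, conjectured for $d=2$ a correspondence with the product of the conjugates of the curve. Logan \cite{logan} proved this for nine isogeny classes by computing equations. He also formulated the conjecture for $d\ge3$, where such computations seem infeasible.

The conjecture says that a piece of the cohomology of the Hilbert modular variety is a tensor product of $d$ factors of rank $2$, in all realizations at once. Our goal is to prove, in every dimension, that there is a single factorization which serves for both the Hodge structure and the Galois action. We give the statements first and discuss them afterwards.

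Let $\Sigma$ be the set of real embeddings of $K$, let $E/K$ be a modular elliptic curve of conductor $\n$, and write $E_v=E\otimes_v\C$ for $v\in\Sigma$. Let $X_0(\n)/\Q$ be the Hilbert modular variety for $\PGL_2$ of level $\Gamma_0(\n)$. The subspace $M\subset H^d(X_0(\n)(\C),\Q)$ with the Hecke eigenvalues of $E$ is a Hodge structure of dimension $2^d$, and $\Gal(\bar\Q/\Q)$ acts on $M\otimes\Q_\ell$ through the comparison with \'etale cohomology. Put $N=\bigotimes_{v\in\Sigma}H^1(E_v,\Q)$.

\begin{defn}
A prime $\ell$ is \emph{admissible} if it is unramified in $K$ and prime to $\n$, and $E$ is ordinary at each prime above $\ell$ of degree greater than $1$. In particular, every totally split prime that is prime to $\n$ is admissible.
\end{defn}

\begin{thm}\label{thm:main}
Suppose that $j(E)\notin\OO_K$. There is an isomorphism of rational Hodge structures $\phi:M\to N$ with the following property. For every admissible $\ell$, each element of an open subgroup of $\Gal(\bar\Q/\Q)$ acts on $M\otimes\Q_\ell$ by an operator of the form
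\[
\phi^{-1}\circ\Big(\bigotimes_{v\in\Sigma}g_v\Big)\circ\phi,\qquad g_v\in\GL\big(H^1(E_v,\Q_\ell)\big).
\]
\end{thm}

\begin{thm}\label{thm:mt}
Suppose that $j(E)\notin\OO_K$, and that $E_v$ is isogenous to $E_w$ only if $w=v\circ\gamma$ for an automorphism $\gamma$ of $K$. Then the Mumford--Tate conjecture holds for $M$ at every admissible $\ell$: the identity component of the Zariski closure of the Galois image in $\GL(M\otimes\Q_\ell)$ is the Mumford--Tate group of $M$, extended to $\Q_\ell$. In particular, in every tensor power of $M$ the Hodge classes are Tate classes and span all Tate classes.
\end{thm}

The second hypothesis of Theorem~\ref{thm:mt} holds for all $E$ if $K/\Q$ is Galois, and for all $K$ if the $E_v$ are pairwise nonisogenous.

To see what is at issue, suppose that the $E_v$ are pairwise nonisogenous. By Brylinski--Labesse \cite{BL} and Nekov\'a\v r \cite{nekovar}, the spaces $M\otimes\Q_\ell$ and $N\otimes\Q_\ell$ are isomorphic representations of an open subgroup of the Galois group. The proof compares traces of Frobenius and does not see the subspace $M\subset M\otimes\Q_\ell$. On the other hand, the existence of $\phi$ is a matter of period relations, of the kind studied by Oda \cite{oda,oda2}, Murty--Ramakrishnan \cite{MR}, Yoshida \cite{yoshida}, and Guitart--Molina \cite{GM}. We prove it for completeness and claim no novelty for it. These relations do not see the Galois action. Thus one obtains two copies of $\lsl_2^d$ in $\End(M\otimes\Q_\ell)$, and the problem is to show that they are equal.

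For $d\le2$ this is automatic, because both are the Lie algebra of the Poincar\'e pairing. For $d\ge3$ they have dimension $3d$ in a Lie algebra of dimension about $2^{2d-1}$. The usual ways of comparing the two realizations are unavailable: $M$ is not known to be the motive of an abelian variety, and Hilbert modular varieties are rigid. To my knowledge the equality was not known for any such $E$.

\begin{remark}
Both theorems would follow from the Oda--Hamahata conjecture, and they fall short of it. We construct no algebraic correspondence. Nor do we prove that $\phi$ itself commutes with the Galois action; under the hypotheses of Theorem~\ref{thm:mt} we prove that it carries the connected monodromy group of $M$ onto that of $N$.
\end{remark}

\begin{remark}
The closest earlier result is that of Ichino and Prasanna \cite{IP}. For two compact quaternionic Shimura varieties with the same ramification at infinity, they realize the Jacquet--Langlands correspondence by a Hodge class, which is Galois invariant if a conjecture of Kottwitz holds. This compares two spaces of dimension $2^r$ without factoring either. In the language of Nekov\'a\v r and Scholl \cite{NS}, Theorem~\ref{thm:main} is a compatibility between the plectic structures on Betti and \'etale cohomology. Loeffler--Zerbes \cite{LZ} and Jiang--Pan \cite{JP} study the plectic structures coming from $p$-adic Hodge theory.
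\end{remark}

Our method has two steps. In Section~\ref{sec:large} we treat Hilbert modular forms of large weight. As in \cite{IP}, we use a larger Shimura variety. Ours is of type $\SO(6,2)^d$ and contains the Hilbert modular variety in its boundary. Residues of Eisenstein series extend the classes from the boundary to the interior, where their cup products see the $d$ factors separately. We show that these products are nonzero by integrating over a real cycle on which an algebraic automorphism agrees with a partial complex conjugation. In weight $2$ the residues are not cohomological and this argument is unavailable. In Section~\ref{sec:two} we therefore approximate $E$ by forms of large weight $\ell$-adically. The Galois action is continuous in the weight, but the Hodge decomposition has no reason to be. The main point is that the tensor factorization nevertheless is: it is determined by ratios of four central $L$-values, and Waldspurger's formula expresses these as ratios of periods that can be interpolated.

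\section{The factorization of the Hodge structure}\label{sec:hodge}

We assume from now on that $d\ge2$.

\begin{notation}
Fix $\bar\Q\subset\C$ and an isomorphism $\C\cong\bar\Q_\ell$. Let $\A$ be the ad\`eles of $K$. For $m\in\Z_{\ge0}^\Sigma$ let $\V_m=\bigotimes_v\Sym^{2m_v}\otimes\det^{-m_v}$. A cuspidal representation $\Pi$ of $\PGL_2(\A)$ has \emph{weight $m$} if each $\Pi_v$ is the discrete series of classical weight $2m_v+2$. The representation attached to $E$ has weight $0$.

Let $B$ be a quaternion algebra over $K$ to which $\Pi$ transfers, and let $S\subseteq\Sigma$ be the set of real places where it splits. Let $X_B$ be the tower of Shimura varieties for $G_B=B^\times/K^\times$. Then
\[
M_B(\Pi):=\Hom_{G_B(\A_f)}\big(\Pi^B_f,H^{|S|}(X_B,\V_m)\big)=\bigotimes_{v\in S}H_v,
\]
where $H_v=H^1(\lsl_2,\SO(2);\Pi_v\otimes\V_{m_v})$ is the sum of a holomorphic and an antiholomorphic line. We call these the two \emph{types} at $v$. They are exchanged by the partial complex conjugation $c_v$. For $B=M_2(K)$ we drop the subscript, and we put
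\[
\s(\Pi)=\bigoplus_{v\in\Sigma}\lsl(H_v)\subset\End M(\Pi).
\]
\end{notation}

The algebra $\End(H_v)$ is generated by $c_v$ and the projections onto the types at $v$. The Poincar\'e pairing $\langle\ ,\ \rangle$ is a tensor product of alternating forms on the $H_v$. It pairs opposite types and satisfies $\langle c_vx,c_vy\rangle=-\langle x,y\rangle$. By \cite{BL}, the semisimplification of $M(\Pi)$ under an open subgroup of $\Gal(\bar\Q/\Q)$ is a Tate twist of the tensor product of the $d$ conjugates of the two-dimensional representation $\rho_\Pi$.

\begin{remark}\label{rem:twist}
For a quadratic character $\eta$, multiplication by the locally constant function $\eta\circ\det$ gives an isomorphism $M(\Pi)\to M(\Pi\otimes\eta)$. It preserves types, commutes with an open subgroup of the Galois group, commutes with the $c_v$ up to sign, and is rational in weight $0$. Since $j(E)\notin\OO_K$, some quadratic twist of $E$ has a prime of multiplicative reduction, and we can take $\eta$ trivial at the primes above a given admissible $\ell$. In proving Theorem~\ref{thm:main} we therefore assume that \emph{$E$ has multiplicative reduction at a prime $\q$}.
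\end{remark}

\subsection{Waldspurger's formula}
Let $\chi\ne\chi'$ be Hecke characters of order dividing $2$, and let $L/K$ be the quadratic extension attached to $\chi\chi'$. For $L\subset B$ put $T=L^\times/K^\times$ and $P(\varphi)=\int_{T(K)\backslash T(\A)}\varphi(t)\chi(\Nm t)\,dt$. We use the following facts \cite{waldspurger}, \cite[Theorems 1.3, 1.4]{YZZ}. For pure tensors $\varphi,\varphi'\in\Pi^B$ and a finite set $R$ of places outside which everything is unramified,
\begin{equation}\label{eq:wald}
P(\varphi)P(\varphi')=c\,\frac{\zeta_K^R(2)L^R(\frac12,\Pi\otimes\chi)L^R(\frac12,\Pi\otimes\chi')}{L^R(1,\Pi,\Ad)L^R(1,\chi\chi')}\prod_{u\in R}\int_{T(K_u)}(t\varphi_u,\varphi'_u)_u\,\chi_u(\Nm t)\,dt_u .
\end{equation}
Here $c\in\Q^\times$ is a constant, $\prod dt_u$ is the Tamagawa measure, and $\prod(\ ,\ )_u$ is the bilinear Petersson pairing for the Tamagawa measure; the local volumes and pairings are $1$ outside $R$. If the two central values are nonzero, there is a unique $B$ for which $P\ne0$. It is split at a real place exactly when $\chi$ and $\chi'$ have the same sign there. It is split at every finite place where $L$ splits or $\Pi$ is unramified.

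For the rest of this section $\Pi$ is attached to $E$, so that $M(\Pi)=M\otimes\C$.

\begin{lemma}\label{lem:chars}
Let $\ell$ be prime to $\n$ and let $\epsilon\in\{\pm1\}^\Sigma$. There are infinitely many quadratic characters $\chi$ of sign $\epsilon$, trivial at the primes dividing $\ell\n/\q$ and unramified at $\q$, with $L(\frac12,\Pi\otimes\chi)\ne0$. The value $\chi(\q)$ depends only on $\prod_v\epsilon_v$.
\end{lemma}

\begin{proof}
Under these local conditions, twisting by $\chi$ multiplies the root number by $\chi(\q)\prod_v\epsilon_v$. So exactly one value of $\chi(\q)$ gives root number $+1$, and for that value \cite[Theorem B]{FH} applies.
\end{proof}

\begin{prop}\label{prop:hodge}
There is an isomorphism of rational Hodge structures $\phi:M\to N$ that carries $\End(H_v)$ to $\End H^1(E_v,\C)$ for every $v$.
\end{prop}

\begin{proof}
Write $a\sim b$ for $a/b\in\Q^\times$, and omit archimedean factors from $L$-functions. If $S\ne\emptyset$, the $c_v$ split $M_B(\Pi)$ into rational eigenlines with rational generators $e_\epsilon$, $\epsilon\in\{\pm1\}^S$. Let $\omega=\sum\Omega^B_\epsilon e_\epsilon$ be nonzero and holomorphic at all places, scaled so that $\bar\omega=(\prod c_v)\omega$. Each $\Omega^B_\epsilon$ is then real or imaginary, and $\langle\omega,\bar\omega\rangle\sim\Omega^B_\epsilon\Omega^B_{-\epsilon}$.

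For $\chi$ as in Lemma~\ref{lem:chars}, attached to $K(\sqrt\delta)$, put $\Lambda(\chi)=\sqrt{\Nm_{K/\Q}\delta}\,L(\frac12,\Pi\otimes\chi)$. The square root is a rational multiple of the Gauss sum of $\chi$. Thus the usual formula for twisted modular symbols (cf.\ \cite{shimura}) gives
\begin{equation}\label{eq:symbol}
\Lambda(\chi)\sim C_1\Omega_\epsilon,
\end{equation}
where $\epsilon$ is the sign of $\chi$ and $C_1$ is independent of $\chi$ and $\epsilon$.

Take two such characters $\chi\neq\chi'$ whose signs agree exactly on $S$, with common value $\epsilon$ there, and let $B$ be the corresponding algebra. Let $\varphi$ be the form given by $\omega$ and a rational pure tensor in $\Pi^B_f$ with nonzero local integrals. Apply \eqref{eq:wald} to $\varphi,\bar\varphi$. Consider the measures for which compact open subgroups have rational volume, maximal compact subgroups at infinity have volume $1$, and the symmetric spaces carry hyperbolic area and length. Up to $\Q^\times$, the Tamagawa measures on $G_B$ and $T$ are these multiplied by
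\[
\pi^{2d-|S|}D_K^{-3/2}\zeta_K(2)^{-1}\quad\text{and}\quad\pi^{d-|S|}|D_K/D_L|^{1/2}L(1,\chi\chi')^{-1},
\]
where $D_K,D_L$ are the discriminants. For our measures the local integrals are rational. At finite places this is because the matrix coefficients are rational, and on a split torus they eventually satisfy linear recurrences. At $v\notin S$ the integral is $1$, and at $v\in S$ it is a rational multiple of $\int_0^\infty4(1+a)^{-2}da=4$. Hence
\[
\frac{|\Omega^B_\epsilon|^2}{|\langle\omega,\bar\omega\rangle|}\sim\pi^d|D_L|^{1/2}\,\frac{L(\frac12,\Pi\otimes\chi)L(\frac12,\Pi\otimes\chi')}{L(1,\Pi,\Ad)}.
\]
Now $\langle\omega,\bar\omega\rangle\in i^{|S|}\R$ and $\sqrt{\Nm(\delta\delta')}\sim i^{d-|S|}|D_L|^{1/2}$. So with $C_2=(\pi i)^d/L(1,\Pi,\Ad)$, which is independent of $S$,
\begin{equation}\label{eq:ratio}
\Omega^B_\epsilon/\Omega^B_{-\epsilon}\sim C_2\Lambda(\chi)\Lambda(\chi').
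\end{equation}

For $S=\Sigma$ we have $B=M_2(K)$, and \eqref{eq:symbol}, \eqref{eq:ratio} give $C_1^2C_2\Omega_\epsilon\Omega_{-\epsilon}\sim1$. For $S=\{v\}$ the variety $X_B$ is a Shimura curve, and the Hodge structure underlying $M_B(\Pi)$ is $H^1(E_v,\Q)$ by \cite{carayol,faltings}. As $E$ has no complex multiplication, the involution $c_v$ on it is independent of $B$ up to sign, as is the ratio of the two periods up to $\Q^\times$ and inversion. In fact $B$ is the same for all our pairs with $S=\{v\}$, since it is split at all finite places other than $\q$. Write $\Omega_v^\pm$ for its periods and $e_v^\pm$ for the generators. If $\epsilon_v=+1$ and $\epsilon'$ is obtained from $\epsilon$ by changing the sign at $v$, then characters of signs $\epsilon$ and $-\epsilon'$ give
\[
\Omega_v^+/\Omega_v^-\sim C_1^2C_2\Omega_\epsilon\Omega_{-\epsilon'}\sim\Omega_\epsilon/\Omega_{\epsilon'}.
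\]
After rescaling the $e_\epsilon$ by rational numbers, $\Omega_\epsilon/\prod_v\Omega_v^{\epsilon_v}$ is therefore independent of $\epsilon$. The map $\phi(e_\epsilon)=\bigotimes_ve_v^{\epsilon_v}$ commutes with the $c_v$ and preserves the holomorphic line. It follows that it preserves the types at every place, and the proposition follows.
\end{proof}

\section{Forms of large weight}\label{sec:large}

\begin{thm}\label{thm:large}
Let $\Pi$ have weight $m$, where $m_v\ge5$ and $|m_v-m_w|\ge5$ for all $v\ne w$. Suppose that $\Pi_\q$ is a twist of the Steinberg representation. Then $\Gal(\bar\Q/\Q)$ normalizes $\s(\Pi)$.
\end{thm}

In this section a subspace is \emph{stable} if an open subgroup of the Galois group preserves it. A map is \emph{equivariant} if it commutes with an open subgroup up to a character.

\begin{lemma}\label{lem:big}
The Lie algebra of the Zariski closure of the Galois image on $M(\Pi)$ acts irreducibly, and its derived algebra has dimension $3d$.
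\end{lemma}

\begin{proof}
The representation $\rho_\Pi$ is irreducible, and the image of inertia at $\q$ contains a nontrivial unipotent element \cite{carayol}. So its Zariski closure contains $\SL_2$. At a fixed $\ell$-adic place, the Hodge--Tate weights of its $d$ conjugates differ by the $d$ distinct numbers $2m_v+1$ \cite{saito}. Hence no two conjugates have potentially isomorphic adjoint representations. By Goursat's lemma the closure of their joint image contains $\SL_2^d$.
\end{proof}

\subsection{An orthogonal Shimura variety}
Let $D$ be the totally definite quaternion algebra over $K$ that is split at all finite places other than $\q$. Let $V$ be the sum of its norm form and two hyperbolic planes, and let $G=\SO(V)$. For $v\in\Sigma$, the oriented negative planes in $V_v$ form a complex manifold of dimension $6$ with two components, on which $G(K_v)=\SO(6,2)$ acts with stabilizer $C_v=\SO(6)\times\SO(2)$. Let $Y$ be the resulting Shimura variety, at a neat level that we shrink as needed. Reversing the orientation at $v$ defines an involution $c_v$ of $Y(\C)$. The invariant K\"ahler form $\omega_v$ of the factor at $v$ represents a multiple of the Chern class of a line bundle defined over a number field.

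The stabilizer $P$ of an isotropic plane has Levi factor $\GL_2\times\SO(D)$, where
\[
\SO(D)=\{(a,b)\in D^\times\times D^\times:\Nm a=\Nm b\}/\GL_1.
\]
Let $\tau$ be an irreducible constituent of the pullback of $\Pi^D$ by $(a,b)\mapsto a$, and form the normalized induction $I(s)=\Ind_P^G(\Pi|\det|^s\otimes\tau)$.

Fix $v\in\Sigma$ and put $(x_1,x_2,x_3,x_4)=(m_v+2,m_v+1,m_v,m_v-1)$. The infinitesimal character of $I_v(\pm3/2)$ is $(x_1,x_2,x_3,\pm x_4)$, for one choice of the last sign. This is the infinitesimal character of a finite-dimensional representation $\W_v$, of highest weight $(m_v-1)(1,1,1,\pm1)$. It is self-dual and has an invariant Hermitian form that is definite on each weight space of $\SO(2)$. Put $\W=\bigotimes\W_v$, and abbreviate $H^q(\mathfrak g_v,C_v;J\otimes\W_v)$ to $H^q(J)$.

Let $\mathfrak u_v$ be the Lie algebra of the unipotent radical of $P$ at $v$. By Kostant's theorem the constituents of $H^*(\mathfrak u_v,\W_v)$ are indexed by the pairs
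\[
y_1>y_2,\qquad y_1=\pm x_i,\quad y_2=\pm x_j,\quad i\ne j.
\]
On such a constituent $\GL_2$ acts through a twist of $\Sym^{y_1-y_2-1}$ with central exponent $y_1+y_2-5$. The pair $(x_i,-x_j)$ with $i<j$ occurs in degree $(i-1)+2+(4-j)=5-(j-i)$.

Let $J_v$ be the unique irreducible submodule of $I_v(-3/2)$, which is the Langlands quotient of $I_v(3/2)$. The first part of the next lemma is an instance of a phenomenon studied by Rohlfs and Speh \cite{RS}.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The inclusion induces an isomorphism
\[
H^3(J_v)\to H^3(I_v(-3/2))\cong H_v.
\]
It takes classes of bidegrees $(3,0)$ and $(0,3)$ to the two types and commutes with $c_v$ up to sign.
\item An irreducible unitary representation of $G(K_v)$ has $H^q=0$ for $q<3$, and only one has $H^3\ne0$. Its $H^3$ is the sum of two lines, of bidegrees $(3,0)$ and $(0,3)$. At every point, the corresponding forms lie in the tensor product of an eigenspace of the Hodge star on $\bigwedge^3\C^6$ and a single weight space of $\SO(2)$ in $\W_v$.
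\end{enumerate}
\end{lemma}

\begin{proof}
(1) We realize irreducible representations as submodules of standard modules. The other constituents of a standard module have Langlands parameters of strictly smaller norm \cite[IV.4.13]{BW}. Consider the standard modules with our infinitesimal character and with parameter smaller than that of $J_v$. A Levi factor $\GL_1$ would have exponent $\pm x_i$, which is too large. So these modules are either tempered, or induced from a discrete series on the Levi factor of $P$ with $s=-(j-i)/2$ and $j-i\le2$. The former have cohomology only in degree $6$. The latter have none below degree $6-(j-i)\ge4$ \cite[III.3.3, III.5.1]{BW}. By induction on the norm, all their constituents have $H^q=0$ for $q\le3$. So the same is true of $I_v(-3/2)/J_v$, which gives the first isomorphism.

The second is \cite[III.3.3]{BW} for the pair $(x_1,-x_4)$, which has degree $2$ and $y_1-y_2-1=2m_v$. Both maps commute with $\mathrm O(2)\subset\GL_2(\R)$, whose second component induces $c_v$. The orbit of $\SL_2(\R)$ through the base point is a holomorphic curve, so with compatible base points a form of bidegree $(3,0)$ or $(0,3)$ gives one of bidegree $(1,0)$ or $(0,1)$.

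(2) By \cite{VZ}, the cohomological unitary representations of the identity component are the $A_{\mathfrak r}(\lambda)$ whose Levi subgroup fixes the line of an extremal weight of $\W_v$. This Levi subgroup lies in a copy of $\mathrm U(3,1)$. The lowest degree is the dimension of the noncompact part of the nilradical of $\mathfrak r$. It is at least $3$, with equality only for $\mathrm U(3,1)$ itself. In that case the noncompact part is a maximal isotropic subspace $F$ of the holomorphic or the antiholomorphic tangent space $\C^6$. We obtain two representations, which the other component of $G(K_v)$ exchanges. The cocycle is supported on the $C_v$-type generated by the product of $\bigwedge^3F$ and the extremal weight vector, and $\bigwedge^3F$ lies in an eigenspace of the star.
\end{proof}

\subsection{Extending classes from the boundary}
Let $\Theta$ be the sum of the residual representations of $G(\A)$ that have archimedean component $J_\infty=\bigotimes J_v$ and are supported on $P$, with $\Pi$ on the factor $\GL_2$.

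\begin{lemma}
The space $\Theta$ is nonzero and is preserved by complex conjugation.
\end{lemma}

\begin{proof}
The partial standard $L$-function of $\tau$ is $L^R(s+\frac12,\Pi)L^R(s-\frac12,\Pi)$. The unramified part of the intertwining operator $I(s)\to I(-s)$ is therefore
\[
\frac{L^R(s-\frac12,\Pi\times\Pi)\,\zeta_K^R(2s)}{L^R(s+\frac32,\Pi\times\Pi)\,\zeta_K^R(2s+1)},
\]
which has a pole at $s=3/2$. The operators at the remaining finite places do not vanish there, as one sees on sections supported in the open cell. At $v\in\Sigma$ the operator converges and has image $J_v$. So the Eisenstein series has a pole, which is simple with square-integrable residue \cite[IV.3.11]{MW}. Thus $\Theta\ne0$. In particular $J_v$ is unitary, so it is the representation of Lemma~\ref{lem:local}(2). The last assertion follows from its uniqueness and from $\bar\Pi=\Pi$.
\end{proof}

\begin{defn}
A homomorphism $J_\infty\to\Theta$ gives a map from $M(\Pi)=\bigotimes H^3(J_v)$ to the harmonic $\W$-valued $3d$-forms on $Y$. We call such a map a \emph{lift}.
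\end{defn}

\begin{prop}\label{prop:lift}
Every lift is equivariant as a map $M(\Pi)\to H^{3d}(Y,\W)$.
\end{prop}

\begin{proof}
Let $j:Y\to Y^*$ be the Baily--Borel compactification and let $H=IH^{3d}(Y^*,\W)$. By \cite{looijenga,SS,BC}, this is the space of square-integrable harmonic forms, and it is the sum $H_{\rm cusp}\oplus H_{\rm res}$ of the contributions of the cuspidal and residual spectra. Let $i:Y_P\to Y^*$ be the union of the boundary strata of dimension $d$. These are connected Hilbert modular varieties. The restriction
\[
\partial:H\to H^{3d}(Y_P,i^*Rj_*\W)
\]
is equivariant. Its target is the cohomology of the Borel--Serre faces of type $P$, and it is computed by the constant term along $P$. So it kills $H_{\rm cusp}$.

We claim that $\partial$ is injective on $H_{\rm res}$. Let $\Xi$ be a residual representation contributing to $H$. Then $\Xi_\infty=J_\infty$ by Lemma~\ref{lem:local}(2). A cuspidal constant term embeds $\Xi$ in $\Ind_Q^G(\sigma\otimes e^\nu)$, with $\sigma$ unitary cuspidal and $\nu$ real and negative. Unitarity at an unramified place bounds $|\nu|$ by the norm $\sqrt{14}$ of the half sum of positive roots. Since all $x_i\ge4$, the Levi factor of $Q$ has no factor $\GL_1$, so $Q=P$. For the same reason the exponent is half a difference of two $x_i$, rather than half a sum, and $\sigma_v$ is a discrete series. The induced representation at $v$ is thus a standard module containing $J_v$, so it is $I_v(-3/2)$. The constant term therefore embeds the sum of all these $\Xi$ in a sum of induced representations with archimedean component $\bigotimes I_v(-3/2)$. The claim follows from Lemma~\ref{lem:local}(1) and the injectivity of cuspidal cohomology for the Levi factor \cite{borel}.

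Thus $H_{\rm cusp}=\ker\partial$ is stable. The class $\sum\omega_v$ is a multiple of an ample class on $Y^*$, so the pairing $\int_Yx\wedge y\wedge(\sum\omega_v)^{3d}$ on $H$ is equivariant and nondegenerate. The orthogonal complement of $H_{\rm cusp}$ is $H_{\rm res}$, which is therefore stable too. It remains to show that $\partial\circ s$ is equivariant for a lift $s$.

Pink's theorem \cite[Theorem 5.3.1]{pink} identifies $i^*R^qj_*\W$, as an \'etale sheaf over a number field, with the automorphic sheaf attached to
\[
\bigoplus_rH^r\Big(\Gamma,H^{q-r}\big(\textstyle\bigoplus_v\mathfrak u_v,\W\big)\Big).
\]
Here $\Gamma$ has finite index in the central subgroup $\OO_K^\times$ of $\GL_2(K)$. A Kostant constituent contributes only if $y_1+y_2$ is independent of $v$. By the spacing of the $m_v$, this forces $y_1$ and $y_2$ to have opposite signs at every $v$, and then the numbers $y_1-y_2$ are distinct. In nonparallel weight the cohomology of a Hilbert modular variety is cuspidal and lies in degree $d$ \cite{harder}. So the target of $\partial$ is just $H^d(Y_P,i^*R^{2d}j_*\W)$.

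The class $\partial s(x)$ lies in the summand given by $(x_1,-x_4)$ at every place. That sheaf is a sum of copies of a single Tate twist of $\V_m$. By the definition of $s$, the components of $\partial s(x)$ on each stratum are pullbacks of classes $x(\varphi)\in H^d(X,\V_m)$, for vectors $\varphi\in\Pi_f$ independent of $x$. Hence $\partial\circ s$ is equivariant.
\end{proof}

\subsection{Cup products and a real cycle}
Fix $v\in\Sigma$. Choose $e\in V$ whose norm is negative at $v$ and positive at the other real places. The reflection in $e$ is an automorphism of the Shimura datum, so it induces an algebraic automorphism $r$ of $Y$ defined over a number field. Put $\Omega=\prod_{w\ne v}\omega_w^2$. For two lifts $s,s'$ and $x,y\in M(\Pi)$, consider the closed form
\[
\mu(x,y)=s(x)\wedge r^*s'(y)\wedge\Omega
\]
with values in $\W\otimes r^*\W$. By Proposition~\ref{prop:lift} its class depends equivariantly on $x\otimes y$. Moreover,
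\begin{equation}\label{eq:vanish}
\mu(x,y)=0\quad\text{if $x$ and $y$ have the same type at some $w\ne v$,}
\end{equation}
because the bidegree at $w$ is then $(8,2)$ or $(2,8)$, on a factor of dimension $6$.

We detect the remaining products on a totally geodesic cycle, in the tradition of Millson and Raghunathan \cite{MiR}. Let $Z\to Y$ be the locally symmetric space of $\SO(e^\perp)$. At $w\ne v$ it consists of the oriented negative planes orthogonal to $e$, which form a complex hypersurface. At $v$ it consists of those containing $e$, which form a totally real submanifold of dimension $6$. The reflection fixes the former and reverses the orientation of the latter. Thus
\begin{equation}\label{eq:coincide}
r=c_v\quad\text{on }Z.
\end{equation}
In particular $r^*\W=\W$ on $Z$, and we can use the self-duality of $\W$ to integrate $\mu(x,y)$ over $Z$. Write $x=x^++x^-$ for the decomposition into types at $v$. Since $Z$ is not compact we need the following lemma.

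\begin{lemma}\label{lem:stokes}
If $\eta=\sum_k\mu(a_k,b_k)$ is exact, then $\sum_k\int_Z\mu(a_k^\pm,b_k^\pm)=0$ for each choice of sign.
\end{lemma}

\begin{proof}
Let $t_1\gg t_2\gg1$ be the id\`elic norms of the coordinates of the split torus on a Siegel set of $G$. The invariant measure has density $t_1^{-6}t_2^{-4}$. The forms in $\Theta$ are supported on $P$, whose modulus is $|\det|^5$, and have exponent $-3/2$. So they are $O((t_1t_2)^{1+\varepsilon})$ \cite[I.4.1]{MW}. Consequently the closed form $\eta^\pm=\sum\mu(a_k^\pm,b_k^\pm)$ is square integrable, with all its derivatives. By \cite{borel2,BC} we can write $\eta^\pm=h+d\beta$, where $h$ is the harmonic projection and $\beta$ is also square integrable with all its derivatives.

By the Sobolev inequality all these forms are $O(t_1^3t_2^2)$. The space $e^\perp$ has Witt index $1$. On its Siegel sets $t_2$ is bounded and the measure has density $t_1^{-5}$. So the forms are integrable on $Z$, and Gaffney's form of Stokes' theorem \cite{gaffney} gives $\int_Z\eta^\pm=\int_Zh$.

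The form $h$ has bidegree $(6,0)$ or $(0,6)$ at $v$, so the representations that it generates are discrete series at $v$ \cite{VZ}. They are therefore cuspidal, by Wallach's argument \cite{wallach}: a nonzero constant term would give a negative exponent at $v$, which a tempered representation does not have. A cuspidal harmonic form defines a compactly supported class \cite{borel}, so $h$ is orthogonal to the exact form $\eta$. Comparing bidegrees gives $(h,h)=(\eta^\pm,h)=(\eta,h)=0$.
\end{proof}

\begin{lemma}\label{lem:positive}
For each sign there are lifts $s,s'$ and a constant $C\ne0$ such that
\[
\int_Z\mu(x^\pm,y^\pm)=C\langle x^\pm,c_vy^\pm\rangle\qquad\text{for all }x,y\in M(\Pi).
\]
\end{lemma}

\begin{proof}
We treat the sign $+$. By \eqref{eq:coincide} the integral is $\pm b(x^+,c_vy^+)$, where
\[
b(x,y)=\int_Zs(x)\wedge s'(y)\wedge\Omega\qquad(x=x^+,\ y=y^-).
\]
The form $b$ pairs only opposite types. For $w\ne v$ the involution $c_w$ preserves $Z$ and $\Omega$, and multiplies the orientation of $Z$ by $(-1)^5$. So $b(c_wx,c_wy)=-b(x,y)$. The $c_w$ permute the pairs of opposite types transitively, and hence $b$ is a multiple of the Poincar\'e pairing.

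Take $x\ne0$ holomorphic at all places and a nonzero lift $s$. By real approximation, after translating $s$ by $G(\A_f)$ we may assume that $\alpha=s(x)$ is nonzero at some point of $Z$. Since $\Theta$ is preserved by conjugation, $\bar\alpha=s'(y)$ for some lift $s'$ and some $y$ of the opposite type. At each point of $Z$, the expression $\alpha\wedge\bar\alpha\wedge\Omega$ is given by a tensor product of sesquilinear forms on the spaces in Lemma~\ref{lem:local}(2). We check that each is a nonzero multiple of a definite form.

On the weight spaces of the $\W_w$ this has been noted. At $v$, the tangent space of $Z$ is the real form $\R^6$ of $\C^6$. There $*\alpha=\pm i\alpha$, so $\alpha\wedge\bar\alpha$ is a fixed nonzero multiple of $|\alpha|^2$ times the volume form. At $w\ne v$, the tangent space is a nondegenerate hyperplane $\C^5\subset\C^6$. Restriction to it is injective on an eigenspace of the star, because the star of a form divisible by the normal covector does not involve that covector. Finally, $\alpha\wedge\bar\alpha\wedge\omega_w^2$ is definite up to a constant on $(3,0)$-forms on $\C^5$. Therefore $b(x,y)$ is a nonzero multiple of $\int_Z|\alpha|^2>0$.
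\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Use the Poincar\'e pairing to identify bilinear forms on $M(\Pi)$ with endomorphisms. Let $\mathcal B\subset\End M(\Pi)$ be the algebra generated by the bilinear forms that factor through the cohomology class of $\mu$, for all choices of $s,s'$. Finitely many choices suffice, so $\mathcal B$ is stable under conjugation.

By \eqref{eq:vanish} the elements of $\mathcal B$ preserve the types at every $w\ne v$. By Lemmas~\ref{lem:stokes} and~\ref{lem:positive}, $\mathcal B$ contains the two operators $x\mapsto c_vx^\pm$, which generate $\End(H_v)$. Hence $\mathcal B=\End(H_v)\otimes\mathcal C$, where $\mathcal C$ is an algebra of diagonal matrices. Now $\mathcal C$ is the centre of $\mathcal B$, so an open subgroup of the Galois group commutes with its idempotents. By Lemma~\ref{lem:big}, $\mathcal C=\C$.

Thus an open subgroup normalizes every $\End(H_v)$, and so acts through $\prod_v\GL(H_v)$. The derived algebra in Lemma~\ref{lem:big} is then contained in $\s(\Pi)$, and equals it for reasons of dimension. The whole Galois group normalizes this derived algebra.
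\end{proof}

\section{Verification in weight two}\label{sec:two}

We return to the representation $\Pi$ attached to $E$ and fix an admissible $\ell$. For each $\p\mid\ell$, the polynomial $X^2-a_\p X+\Nm\p$ has a simple root $\alpha_\p$ of valuation less than that of $\ell$, and $\alpha_\p\ne1$. Let $\varphi\in\Pi_f$ be the vector that is new away from $\ell$ and is an Iwahori-fixed $U_\p$-eigenvector of eigenvalue $\alpha_\p$ at each $\p\mid\ell$. In this section all quaternion algebras $B$ are split at all finite places, and we identify $G_B(\A_f)$ with $\PGL_2(\A_f)$.

\subsection{Approximation by forms of large weight}
We use overconvergent cohomology, due to Ash and Stevens; see \cite{urban,BDJ}. Let $\OO$ be the ring of integers in a sufficiently large finite extension of $\Q_\ell$. In weight $m$, the Iwahori subgroup $\mathcal I$ at $\ell$ acts on the Tate algebra $\OO\langle z_v:v\in\Sigma\rangle$ by
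\[
\left(\begin{pmatrix}a&b\\c&d\end{pmatrix}F\right)(z)=\prod_v\left(\frac{(a_v+c_vz_v)^2}{a_vd_v-b_vc_v}\right)^{m_v}F\left(\frac{b+dz}{a+cz}\right).
\]
The matrix $\mathrm{diag}(1,\ell)$ at $\p$ acts by multiplying the variables above $\p$ by $\ell$. The $\OO$-dual $\D_m$ is an inverse limit of finite $\mathcal I$-modules, so the Galois group acts on the cohomology of $X$ with coefficients in it.

Restriction to polynomials of degree at most $2m_v$ in $z_v$ gives a \emph{specialization} $\D_m[1/\ell]\to\V_m$. Its kernel has a finite filtration, on each step of which some $U_\p$ is divisible by $\ell$. So specialization is an isomorphism on the part of cohomology where every $U_\p$ has valuation less than that of $\ell$.

Let $m(n)=n!\,(5,10,\dots,5d)$ for $n\ge2$, and let $m(\infty)=0$. For each $k$ we have $\D_{m(n)}/\ell^k=\D_0/\ell^k$ when $n$ is large. We say that classes $x_n$ with coefficients in $\D_{m(n)}$ \emph{converge} to $x_\infty$ if, for each $k$, their reductions modulo $\ell^k$ eventually agree with that of $x_\infty$. Put $\Pi_\infty=\Pi$ and $\varphi_\infty=\varphi$; in this section the subscript $\infty$ always denotes the limit.

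\begin{prop}\label{prop:family}
For large $n$ there are a cuspidal representation $\Pi_n$ of weight $m(n)$ and a pure tensor $\varphi_n\in\Pi_{n,f}$, new away from $\ell$, with the following properties.
\begin{enumerate}
\item $\Pi_{n,\q}\cong\Pi_\q$, and $a_u(\Pi_n)\to a_u(\Pi)$ for all primes $u\nmid\ell\n$.
\item For each $B$ there are $2^{|S|}$ convergent sequences of classes in $H_c^{|S|}(X_B,\D_{m(n)})$, at a fixed level, whose specializations form a basis of $M_B(\Pi_n)\otimes\varphi_n$ for all large $n$ and for $n=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Shrink the level $\Gamma_0(\ell\n)$ at an auxiliary prime to make it neat. A triangulation gives a finite complex $C_n$ of Banach spaces computing $H_c^*(X_B,\D_{m(n)})[1/\ell]$. The spaces are independent of $n$. The differentials, and suitable chain maps representing the Hecke operators, converge in norm as $n\to\infty$, and $U=\prod U_\p$ is compact.

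For $n=\infty$, consider the generalized eigenspace of the system of eigenvalues of $\varphi$ on the part of level $\Gamma_0(\ell\n)$. By specialization and multiplicity one it is $M_B(\Pi)\otimes\varphi$, in degree $|S|$. Choose a Hecke operator $t$, divisible by $U$ and by the projector to level $\Gamma_0(\ell\n)$, whose generalized $1$-eigenspace on cohomology is exactly this. To find one, separate our system from the finitely many others of no larger slope, and multiply by a high power of $U/\prod\alpha_\p$.

The Riesz projectors \cite{serre} of $t$ on $C_n$ for the eigenvalues in a small disc around $1$ converge in norm. They cut out finite-dimensional complexes of constant dimensions with convergent differentials. The limit complex is exact outside one degree, so by semicontinuity the ranks of the differentials are eventually constant. Thus the cohomology has dimension $2^{|S|}$, and it has bases represented by convergent cocycles, which we scale to be integral.

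The matrices of the Hecke operators in these bases converge. So the valuations of the eigenvalues of the $U_\p$ are eventually those of the $\alpha_\p$, and the classes are classical. They are cuspidal because $m(n)$ is not parallel. A cuspidal representation contributes $2^{|S|}$ times the dimension of a generalized eigenspace in its finite part. Hence exactly one representation occurs, and that eigenspace is a line. It is spanned by a pure tensor, and the conductor away from $\ell$ is $\n$. The eigenvalue $\pm1$ of $U_\q$ is eventually constant, which gives (1). Finally, define $\Pi_n,\varphi_n$ using $B=M_2(K)$. For any other $B$, the transfer of $\Pi_n$ has $t$-eigenvalue close to $1$, so it is the representation just found.
\end{proof}

\subsection{Interpolation of periods}
For each $\epsilon$ choose a character $\chi_\epsilon$ as in Lemma~\ref{lem:chars}. We use two kinds of triples $(B,T,\xi)$, where $T\subset G_B$ is a torus and $\xi$ a character of it.
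\begin{enumerate}
\item[(a)] $B=M_2(K)$, $T$ is the diagonal torus, and $\xi=\chi_\epsilon$.
\item[(b)] The signs $\epsilon,\epsilon'$ differ at exactly two places $v,w$, the algebra $B$ is ramified exactly at $v,w$, the torus $T$ is attached to $\chi_\epsilon\chi_{\epsilon'}$, and $\xi=\chi_\epsilon\circ\Nm$.
\end{enumerate}
In both cases $T$ is split at all primes dividing $\ell\n$, and $\xi$ is trivial at those other than $\q$. In case (b), $B$ is the algebra on which the period \eqref{eq:wald} of $\Pi$ is nonzero.

Polynomials of degree at most $2$ form the adjoint representation, and the stabilizer of $Q=1+\ell z$ is a split torus. Choose $g\in\PGL_2(\A_f)$ as follows. At $\ell$, the torus $g^{-1}Tg$ is the stabilizer of $Q$. At the primes dividing $\n$ it is the diagonal torus. At the remaining primes $u$, the $(T,\xi)$-equivariant functional on $\Pi_u$ is nonzero on $g_u\varphi_u$, and $g_u=1$ for almost all $u$.

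The polynomial $Q^m=\prod_v(1+\ell z_v)^{m_v}$ is fixed by $g^{-1}Tg\cap\mathcal I$. We may therefore pull a class back to the locally symmetric space of $T$ by $t\mapsto tg$, evaluate on $Q^{m(n)}$, and integrate against $\xi$. This defines
\[
P_n:H_c^{|S|}(X_B,\D_{m(n)})\to\OO.
\]
Since $Q^{m(n)}\to1$, we have $P_n(x_n)\to P_\infty(x_\infty)$ for every convergent sequence.

The functional $P_n$ factors through specialization, where it is a toric period with coefficient vector $(g_\ell Q)^{m(n)}$. At each place of $\Sigma$, the vector $g_\ell Q$ is one of the two vectors of discriminant $\ell^2$ in the complexified Lie algebra of $T$, and $m(n)$ is even. So if two triples have the same $B$ and the same signs on $S$, their archimedean data are conjugate.

\begin{lemma}\label{lem:nonzero}
The functional $P_\infty$ is nonzero on $M_B(\Pi)\otimes\varphi$.
\end{lemma}

\begin{proof}
The global period is a nonzero product of local functionals. At infinity these are nonzero on the vectors of weight $2$, and at the primes dividing $\n$ they are nonzero on the new vector. It remains to treat $\p\mid\ell$.

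The translates of $\varphi_\p$ are indexed by the balls in $\mathbb P^1(K_\p)$. The local functional gives a nonzero function $\psi$ on balls, invariant under a split torus, whose sum over the maximal subballs of a ball $b$ is $\alpha_\p\psi(b)$. Since $Q$ has no zero in the unit disc, the value we need is that on a ball containing neither fixed point of the torus. The torus is transitive on such balls at a given distance from its axis, so if $\psi$ vanishes on one of them it vanishes on all. For a ball $b$ containing exactly one fixed point we would then have $\alpha_\p\psi(b)=\psi(b)$, so $\psi(b)=0$. By subdividing, $\psi$ would vanish on all balls, a contradiction.
\end{proof}

Let $P_{\epsilon,n}$ be the functional of type (a) for $\chi_\epsilon$. Hecke's integral factors it on $M(\Pi_n)\otimes\varphi_n$ as
\begin{equation}\label{eq:hecke}
P_{\epsilon,n}=z_n(\epsilon)\bigotimes_v\zeta_{v,n}^{\epsilon_v},\qquad z_n(\epsilon)=L^R(\tfrac12,\Pi_n\otimes\chi_\epsilon)\prod_{u\in R\text{ finite}}Z_u(g_u\varphi_{n,u},\chi_{\epsilon,u}).
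\end{equation}
Here the $Z_u$ are local zeta integrals, $R$ is a large set independent of $n$, and $\zeta^\pm_{v,n}$ are functionals on $H_v$ with opposite eigenvalues under $c_v$. By Lemma~\ref{lem:nonzero} and convergence, all factors are nonzero for large $n$.

The individual numbers $z_n(\epsilon)$ are not expected to be algebraic, and they have no reason to converge $\ell$-adically. We need only the following ratios.

\begin{prop}\label{prop:cross}
Let $\epsilon_1,\dots,\epsilon_4$ agree outside two places $v,w$, and take the values $(+,+)$, $(-,-)$, $(+,-)$, $(-,+)$ there. Then in $\bar\Q_\ell$
\[
\frac{z_n(\epsilon_1)z_n(\epsilon_2)}{z_n(\epsilon_3)z_n(\epsilon_4)}\longrightarrow\frac{z_\infty(\epsilon_1)z_\infty(\epsilon_2)}{z_\infty(\epsilon_3)z_\infty(\epsilon_4)}.
\]
\end{prop}

\begin{proof}
The pairs $(\epsilon_1,\epsilon_2)$ and $(\epsilon_3,\epsilon_4)$ give functionals $P'_n,P''_n$ of type (b) on the same space $M_B(\Pi_n)\otimes\varphi_n$. They have the same eigenvalues under the partial conjugations, so they are proportional. By Proposition~\ref{prop:family} and Lemma~\ref{lem:nonzero}, $P'_n/P''_n$ converges to the finite nonzero limit $P'_\infty/P''_\infty$.

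By \eqref{eq:wald} and \eqref{eq:hecke}, both $(P'_n/P''_n)^2$ and the ratio in the statement are equal to
\[
\frac{L^R(\frac12,\Pi_n\otimes\chi_{\epsilon_1})L^R(\frac12,\Pi_n\otimes\chi_{\epsilon_2})}{L^R(\frac12,\Pi_n\otimes\chi_{\epsilon_3})L^R(\frac12,\Pi_n\otimes\chi_{\epsilon_4})}
\]
times a constant independent of $n$ and a product of ratios of local integrals. At infinity and at the primes dividing $\ell\n/\q$, the local integrals in the numerator and denominator are the same, and they cancel. At $\q$ their ratio is independent of $n$. At the other primes $u\in R$ the representation is unramified, and the ratio is a fixed rational function of $a_u(\Pi_n)$, by the formulas for the spherical function and the spherical Whittaker function. By the choice of $g_u$ this rational function is regular and nonzero at $a_u(\Pi)$. So all these factors converge to their nonzero values at $n=\infty$.
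\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n$ large or infinite, use the $P_{\epsilon,n}$ as coordinates to identify $M(\Pi_n)$ with $(\bar\Q_\ell^2)^{\otimes\Sigma}$. Let $\s_0$ be the standard copy of $\lsl_2^d$ acting on this space. By \eqref{eq:hecke},
\[
\s(\Pi_n)=z_n\s_0z_n^{-1},
\]
where $z_n$ is the diagonal matrix with entries $z_n(\epsilon)$. We may multiply $z_n$ by a tensor product of diagonal matrices without changing this. So we can arrange that $z_n(\epsilon)=1$ whenever $\epsilon$ has at most one minus sign. By induction on the number of minus signs, the other entries are then fixed monomials in the ratios of Proposition~\ref{prop:cross}. With this normalization $z_n\to z_\infty$.

Let $\sigma\in\Gal(\bar\Q/\Q)$. If a sequence $x_n$ converges to $x_\infty$, then $\sigma x_n$ converges to $\sigma x_\infty$, because the \'etale sheaves agree modulo $\ell^k$. Applying the $P_{\epsilon,n}$ to the bases of Proposition~\ref{prop:family} and their images under $\sigma$, we see that the matrix of $\sigma$ on $M(\Pi_n)$ converges to its matrix on $M(\Pi)$. By Theorem~\ref{thm:large} the former normalizes $z_n\s_0z_n^{-1}$. So the latter normalizes $\s(\Pi)$.

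An open subgroup then normalizes each simple factor $\lsl(H_v)$. By Proposition~\ref{prop:hodge} and the Skolem--Noether theorem, its elements act in the form stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mt}]
Let $\s\subset\End M$ be the rational form $\phi^{-1}\big(\bigoplus_v\lsl(H^1(E_v,\Q))\big)\phi$ of $\s(\Pi)$. Let $\Gamma$ be the group of automorphisms $\gamma$ of $K$ such that $E^\gamma$ is geometrically isogenous to $E$. By hypothesis, the number $e$ of isogeny classes among the $E_v$ is the number of orbits of $\Gamma$ on $\Sigma$.

Since $E$ has no complex multiplication, $\Pi^\gamma$ is a quadratic twist of $\Pi$ for $\gamma\in\Gamma$. Compose the automorphism of the tower $X$ induced by $\gamma$ with the map of Remark~\ref{rem:twist}. We obtain an automorphism $A_\gamma$ of the rational Hodge structure $M$ that commutes with an open subgroup of the Galois group. It permutes the simple factors of $\s$ as $\gamma$ permutes $\Sigma$. So the centralizer $\mathfrak c$ of all the $A_\gamma$ in $\Q\oplus\s$ has dimension at most $1+3e$.

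The Lie algebra of the Mumford--Tate group of $M$ lies in $\mathfrak c$ by Proposition~\ref{prop:hodge}. The Lie algebra of the monodromy group lies in $\mathfrak c\otimes\Q_\ell$ by Theorem~\ref{thm:main}. For $N$, both groups have dimension $1+3e$, by the description of these groups for a product of elliptic curves without complex multiplication \cite{serre2,faltings}. The Hodge structures $M$ and $N$ are isomorphic, and the semisimplification of $M\otimes\Q_\ell$ is $N\otimes\Q_\ell$ on an open subgroup. So both Lie algebras for $M$ have dimension at least $1+3e$, and both inclusions are equalities.
\end{proof}

\section{Examples}

\subsection{Fields of any degree}
Suppose that, for some rational prime $p$, the invariant $j(E)$ is nonintegral at exactly one prime above $p$, and that this prime is unramified of degree $1$. For each $v$ there is then a $p$-adic place of $\bar\Q$ at which $j(E_v)$ is the only nonintegral conjugate. Potentially multiplicative reduction is invariant under isogeny, so the $E_v$ are pairwise nonisogenous. If $E$ is modular, Theorem~\ref{thm:mt} applies, and both groups are the image of $\GL_2^d$ in $\GL_{2^d}$.

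\subsection{Hilbert modular threefolds}
Elliptic curves over totally real cubic fields are modular \cite{DNS}. Thus over $\Q(\cos(2\pi/7))$, for instance, Theorem~\ref{thm:mt} holds for every curve with nonintegral $j$-invariant and every $\ell\equiv\pm1\bmod7$ prime to its conductor. For any cubic field, Cayley's hyperdeterminant on $\Q^2\otimes\Q^2\otimes\Q^2$ gives a Hodge class of degree $12$ on the fourth power of the threefold. It is not a combination of products of the Poincar\'e pairing, and we know no algebraic cycle representing it. Theorem~\ref{thm:main} shows that it is a Tate class at every admissible prime.

\subsection{Base change from $\Q$}
Let $E/\Q$ have nonintegral $j$-invariant, and let $K$ be a totally real solvable Galois extension of degree $2r$, so that $E$ is modular over $K$. Then $M\cong H^1(E,\Q)^{\otimes2r}$ contains a space of Hodge classes of dimension $\frac1{r+1}\binom{2r}r$. These lie in the middle cohomology of the Hilbert modular variety itself. For $r=1$ they come from Hirzebruch--Zagier curves, and for $r=2$ their algebraicity is studied by Ramakrishnan \cite{ramakrishnan}. Comparing $M$ with $N$ in each realization separately shows only that the spaces of Hodge and Tate classes have the same dimension. By Theorem~\ref{thm:mt}, for every $r$ and every admissible $\ell$ they span the same subspace of $M\otimes\Q_\ell$.

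\end{document}
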